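# The Anosov–Katok and Fathi–Herman theorems in the real-analytic category

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a circle act nontrivially on a closed connected real-analytic manifold of dimension at least two, preserving a volume form or a symplectic form. We construct real-analytic weakly mixing diffeomorphisms that preserve the form and whose only ergodic measures are the volume and the Dirac masses on a copy of the fixed set of the action. Actions without fixed points yield analytic minimal, uniquely ergodic diffeomorphisms. Hamiltonian actions with finitely many fixed points yield analytic weakly mixing pseudo-rotations.

## 1. Introduction

Anosov and Katok [AK] constructed $C^\infty$ ergodic and weakly mixing volume-preserving diffeomorphisms on every compact manifold of dimension at least two with a nontrivial circle action. Fathi and Herman [FH] obtained minimal, uniquely ergodic diffeomorphisms when the action has no fixed point. Fayad and Katok [FK1] obtained area-preserving maps of $S^2$ with exactly three ergodic measures. Le Roux and Seyfaddini [LS] extended this to toric symplectic manifolds and asked whether the toric hypothesis is necessary.

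All these maps are limits of conjugates of rotations. Making them real-analytic is a long-standing problem [FK1, §7.1], because the domains of holomorphy shrink as the conjugacies are composed. To my knowledge, analytic constructions of this kind were known only in the following cases.

* **Tori:** Furstenberg [Fu]; see Banerjee–Kunde [BK] for a general scheme.
* **Odd-dimensional spheres:** Fayad–Katok [FK2], and Farré [Fa] for weak mixing. The method of [FK2] also applies to compact Lie groups and some of their homogeneous spaces.
* **The annulus, the disk and $S^2$:** Berger [B1, B2]. Building on his work, Delaporte [D1, D2] obtained ergodic examples on the disk and the sphere, and examples with three ergodic measures.

Each of these constructions uses an explicit global complex model with many automorphisms. Berger [B2, §2] asks on which other symplectic manifolds, and on which other manifolds with a volume form, an analytic approximation-by-conjugacy principle holds. We prove a local form of such a principle on all closed ones with a circle action, and deduce the following theorem.

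Throughout, $M$ is a closed connected real-analytic manifold of dimension $d\ge2$. The form $\omega$ is a real-analytic volume form or symplectic form, $k\in\{d,2\}$ is its degree, and $\mu$ is the associated probability measure. We fix an effective analytic action $(R_t)$ of $\mathbb T=\mathbb R/\mathbb Z$ preserving $\omega$. Its generator is $X$, and its fixed set, possibly empty, is $\mathrm{Fix}$.

**Theorem A.** *There are a real-analytic diffeomorphism $f$ of $M$ preserving $\omega$, and a $C^1$ embedding $\iota:\mathrm{Fix}\to M$ whose image is fixed pointwise by $f$, such that:*

1. *$f$ is weakly mixing for $\mu$ and has zero topological entropy;*
2. *the ergodic invariant probability measures of $f$ are $\mu$ and the Dirac masses at the points of $\iota(\mathrm{Fix})$;*
3. *for some irrational $\alpha$ and all $p\in\mathrm{Fix}$, the map $D_{\iota(p)}f$ is conjugate to $D_pR_\alpha$.*

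*On a complex neighbourhood of $M$ that depends only on $(M,\omega,R)$, the map $f$ can be taken holomorphic and arbitrarily close to any given $R_t$. If the action is Hamiltonian, so is $f$.*

**Corollary B.**

1. *If $M$ admits a nontrivial smooth circle action, then every analytic volume form on $M$ is preserved by an analytic weakly mixing diffeomorphism of zero entropy.*
2. *If the action has no fixed point, this diffeomorphism can be taken minimal and uniquely ergodic.*
3. *If $(M,\omega)$ is symplectic and admits a smooth Hamiltonian circle action with $\ell<\infty$ fixed points, then it has an analytic weakly mixing Hamiltonian diffeomorphism with exactly $\ell$ periodic points and $\ell+1$ ergodic measures. The periodic points are fixed, elliptic and Lyapunov unstable.*

Indeed, after dividing by its kernel, a smooth action is conjugate to an effective analytic one preserving $\omega$. In the volume case this follows from [Il], uniqueness of the analytic structure, averaging and Moser's argument. In the symplectic case it follows from [KL].

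Part 1 applies to all spheres. Part 2 applies to $B\times S^1$ for every closed connected oriented $B$ of positive dimension. Part 3 applies to $\mathbb{CP}^n$, all toric manifolds and all flag manifolds. Since the complex Grassmannian $\mathrm{Gr}(2,4)$ is not toric, it also answers the question of [LS], which was posed in class $C^\infty$.

### The method

From Berger [B2] we take the idea of gluing an entire automorphism to the identity at the cost of a small deformation of the complex structure. In a local chart this can be done once. It cannot be iterated directly, because the resulting conjugacy sends complex points far outside every other chart.

We therefore never compose the conjugacies in the complex domain. A conjugacy $h$ commuting with a rational rotation $R_\alpha$ is turned into an *operator* (Proposition 5). For $\beta\ne\alpha$ close to $\alpha$, it sends holomorphic maps $g$ near $R_\beta$ to holomorphic maps near $R_\alpha$. On $M$, the output is conjugate to $g$ by a map close to $h$. These operators can be composed.

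To build the operator, we straighten $g$ on the complex region where $h$ is to be inserted. This requires a single-valued time function on that region. Such regions are provided by a polynomial convexity result (Lemma 2). Regluing in straightening coordinates is inspired by the inverse renormalization of Yoccoz [Yo] and Pérez-Marco [PM].

The resulting principle, Theorem C, allows at each step a conjugacy localized in one chart. We do not treat arbitrary schemes in the sense of [B2] or manifolds with boundary, and we do not control the arithmetic of $\alpha$.

### Tools

We use standard Stein theory [Hö, Fo] and the following two theorems.

**Rossi's local maximum principle** [St, Theorem 2.1.8]. Let $\mathcal T\subset\mathbb C^n$ be compact, with polynomial hull $\widehat{\mathcal T}$, and let $E\subset\widehat{\mathcal T}\setminus\mathcal T$ be compact. A function holomorphic near $E$ attains its maximum modulus over $E$ on the boundary of $E$ relative to $\widehat{\mathcal T}$.

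**Michael's selection theorem** [Mi]. A lower semicontinuous map from a metric space to the nonempty closed convex subsets of a Fréchet space has a continuous selection, whose value at one point may be prescribed. In particular, a continuous linear surjection of Fréchet spaces has a continuous right inverse sending $0$ to $0$.

## 2. Setting

Spaces of maps and forms carry the compact-open $C^\infty$ topology.

Let $M^c=\{\rho<1\}$ be a thin Grauert tube of an invariant analytic metric, to which $\omega$ and the action extend holomorphically. It has an antiholomorphic involution $\sigma$ with fixed set $M$. The function $\rho\geq0$ is strictly plurisubharmonic, vanishes exactly on $M$, and is invariant under $\sigma$ and the action. The sets $W_r=\{\rho<r\}$, $0<r\le1$, are Stein and deformation retract onto $M$. They are relatively compact for $r<1$.

An object is called *real* if it is compatible with the conjugations. For a map this means $g\sigma=\sigma g$, and for a form $\sigma^*\omega'=\overline{\omega'}$. To *interpolate* between nearby maps means to join them by short geodesics of an invariant metric, using a cutoff function.

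The kernel of $\omega$ in the complexified tangent bundle of $M^c$ is $T^{0,1}$. Hence **every local diffeomorphism of $M^c$ preserving $\omega$ is holomorphic.**

### Charts

A *chart* consists of a number $a>0$, an integer $m\ge1$, a function $u:\mathbb R^d\to\mathbb C$, and an analytic map $\kappa$ from $\{|z|<3a\}\subset\mathbb R^d$ onto an invariant open subset of $M$. We require that $\kappa^*\omega$ has constant coefficients and that one of the following holds.

* **Type I.** The coordinates are $(t,z)\in\mathbb R\times\mathbb R^{d-1}$, and $X=\partial_t$. The map $\kappa$ is the quotient by $(t,z)\mapsto(t+1/m,Bz)$ with $B$ orthogonal, and $u=e^{2\pi imt}$.
* **Type II.** The coordinate is $z\in\mathbb R^d$, and $\kappa$ is a diffeomorphism conjugating an orthogonal representation to the action. The function $u$ is $\mathbb R$-linear and $u\circ R_s=e^{2\pi ims}u$.

The slice theorem and Moser's argument give charts around every orbit. (The radial homotopy in $z$ keeps Moser's argument analytic and equivariant.) Put $v=\bar u$ on $\mathbb R^d$. The functions $u$, $v$, $z\cdot z=\sum z_i^2$ and the field $X$ extend holomorphically to $\mathbb C^d$ and descend through $\kappa$.

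The *core* of a chart is $O=\kappa\{|z|<a,\ u\ne0\}$. Fix finitely many charts whose cores cover $M\setminus\mathrm{Fix}$. Near a fixed point, this is achieved by taking for $u$ each weight coordinate in turn. We include two *special charts*: a chart of type I around a free orbit, with $m=1$ and $B=\mathrm{Id}$, and the chart obtained from it by using $t-4z_1/a$ as first coordinate.

For small $b\in(0,a)$, each $\kappa$ extends to a holomorphic covering from $\{|\operatorname{Re}z|<3a,\ |\operatorname{Im}|<b\}$ onto an open subset of $M^c$ that deformation retracts onto one orbit. Here $\operatorname{Im}$ is the imaginary part of the whole coordinate vector. Choose $r_0<1$ so small that, for every chart, $W=W_{r_0}$ misses the compact set $\kappa\{|\operatorname{Re}z|\le5a/2,\ |\operatorname{Im}|=b/2\}$. Then
$$N=W\cap\kappa\{\operatorname{Re}(z\cdot z)<4a^2,\ |\operatorname{Im}|<b/2\}$$
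is invariant, and its boundary in $W$ lies in $\{\operatorname{Re}(z\cdot z)=4a^2\}$.

### Elementary conjugacies

For an open subset $S$ of $M$ or of $\mathbb R^d$, let $\mathcal H(S)$ be the group of time-one maps of fields $Y_s$ with $i_{Y_s}\omega=dG_s$. Here $G_s$ is a smooth family of $(k-2)$-forms supported in a compact subset of $S$.

Call an integer $q\ge1$ *admissible* if it is prime to $2m$ for every chart. Then
$$O_q=\{x\in O:\ u(x)^q\notin(-\infty,0]\}$$
is the disjoint union of the $q$ translates, under the powers of $R_{1/q}$, of the *sector* $\{x\in O:|\arg u|<\pi/q\}$.

A diffeomorphism is *$q$-elementary* if, for some chart, it is an element of $\mathcal H(O_q)$ generated by $R_{1/q}$-invariant forms $G_s$. Every element of $\mathcal H(\text{sector})$ extends to a $q$-elementary map. Elementary maps are the identity near $\mathrm{Fix}$, and their inverses are elementary.

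## 3. Two approximation lemmas

The first lemma is a real version of the Andersén–Lempert argument [AL]; compare [B1].

**Lemma 1.** *Let $\omega_0$ be a constant real volume or symplectic form on $\mathbb C^d$, let $Q$ be a real entire function, and let $h\in\mathcal H(\mathbb R^d\cap\{Q>0\})$. There are real polynomial automorphisms $A_j$ of $\mathbb C^d$ preserving $\omega_0$ such that $A_j\to h$ on $\mathbb R^d$ and $A_j\to\mathrm{id}$ on $\{\operatorname{Re}Q<0\}$.*

*Proof.* Fix a large real ball, a compact subset of $\{\operatorname{Re}Q<0\}$, and a large order of differentiability $n$. Let $G_s$ generate $h$. Then $G_s=\chi_0(Q)G_s$ for some smooth $\chi_0:\mathbb R\to\mathbb R$ vanishing near $(-\infty,0]$. First approximate $G_s$ in $C^n$ on the ball by a real form $G'_s$ that is polynomial in all variables.

Next, for large $T$, apply Mergelyan's theorem on
$$[-T,T]\cup\{|\zeta|\le T,\ \operatorname{Re}\zeta\le0\}$$
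to $\chi_0^{(n)}$, extended by zero on the half-disk. Integrating $n$ times and symmetrizing gives a real polynomial $\chi$ that is $C^n$-close to $\chi_0$ on the interval and arbitrarily small on the half-disk.

A high Taylor polynomial of $\chi(Q)G'_s$ is then close to $G_s$ on the ball and small near the compact set. Its time-one map is close to $h$ on a slightly smaller ball, and close to the identity near the compact set.

A real polynomial $(k-2)$-form is a sum of terms $\ell^p\nu$, with $\ell$ a real linear function and $\nu$ a constant real form. The field of such a term is $p\ell^{p-1}e$, where $i_e\omega_0=d\ell\wedge\nu$. In both the volume and the symplectic case, $\ell(e)=0$. So its flow consists of the polynomial automorphisms $x\mapsto x+sp\,\ell(x)^{p-1}e$. By the Lie–Trotter formula, compositions of these maps approximate the time-one map above uniformly on a complex neighbourhood of both sets. A diagonal argument finishes the proof. ∎

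On $\mathbb C^2$, with coordinates $(x,y)$, put $U=x+iy$ and $V=x-iy$. An *angle* on a subset of $\{UV\ne0\}$ is a continuous function $\theta$ with $e^{4\pi i\theta}=U/V$.

**Lemma 2.** *Let $\mathbb B\subset\mathbb C^2$ be a closed ball centred at $0$. Let $L\subset\mathbb B\cap\mathbb R^2$ be compact and disjoint from the closed unit disk and from the negative $x$-axis. There is a real polynomial $Q$, with $Q>6$ on $L$, such that $\mathbb B\cap\{\operatorname{Re}Q\ge0\}$ is contained in $\{\operatorname{Re}UV>1\}$ and carries an angle satisfying $\theta\circ\sigma=\bar\theta$.*

*Proof.* **Step 1: a coordinate function.** Let $\mathbb B'\supset\mathbb B$ be a concentric open ball of radius $T$, and put
$$K=\overline{\mathbb B'}\cap\bigl(\{\operatorname{Re}UV\le1\}\cup((-\infty,0]\times\{0\})\bigr).$$
Choose $c>1$ with $x^2+y^2>c$ on $L$. Let $S_0$ be the complement in $\mathbb R^2$ of the disk $\{x^2+y^2\le c\}$ and the negative axis.

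Some element of $\mathcal H(S_0)$ moves $L$ into $\{x>T+2\}$. Indeed, push $L$ radially far out, using the argument as Hamiltonian, then translate it to the right, and cut off both Hamiltonians. Approximate this map by an automorphism $A$, using Lemma 1 with the function $x^2+y^2-c$. Then $P=x\circ A-T-1$ satisfies
$$\operatorname{Re}P<0\ \text{ on }K,\qquad P>0\ \text{ on }L.$$
For $S\subset\mathbb C$ write $\mathbb B_S=\mathbb B\cap P^{-1}(S)$.

**Step 2: angles near the fibres.** Call an angle on a $\sigma$-invariant set *normalized* if $\theta\circ\sigma=\bar\theta$ and $\theta\in(-\frac12,\frac12)$ at real points.

Let $\operatorname{Re}\zeta\ge0$. The fibre $P^{-1}(\zeta)$ is an embedded copy of $\mathbb C$. By the maximum principle, the components of its intersection with $\mathbb B'$ are simply connected. They miss $K$, so they carry angles.

Suppose $\zeta$ is real. A component containing real points is a symmetric simply connected planar domain, so its real points form an interval. This interval misses the negative axis. Hence the component has a normalized angle. The other components come in conjugate pairs, on which we choose conjugate angles.

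An angle on a compact fibre $\mathbb B_{\{\zeta\}}$ extends to a neighbourhood, and a normalized one stays normalized. By compactness there is $\varepsilon>0$ with the following property. For all integers $i,j\ge0$ there is an angle $\theta_{ij}$ on the part of $\mathbb B$ over the closed square of side $3\varepsilon$ centred at $((i+\frac12)\varepsilon,j\varepsilon)$, and $\theta_{i0}$ is normalized.

The differences $n_{ij}=\theta_{i,j-1}-\theta_{ij}$ are locally constant. Their domains are compact and only finitely many are nonempty. So all their values lie in one finite nonempty set $\Lambda\subset\frac12\mathbb Z$.

**Step 3: a global angle.** We give each value of $n_{ij}$ its own lane in the $P$-plane. For words $w=w_1\dots w_j$ in the alphabet $\Lambda$, choose nonempty open intervals $I_{i,w}$ as follows. Put $I_{i,\emptyset}=(i\varepsilon,(i+1)\varepsilon)$, and let the $I_{i,wn}$, $n\in\Lambda$, be disjoint subintervals of $I_{i,w}$. The rectangles
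$$T_{i,w}=I_{i,w}\times\bigl((j-\tfrac12)\varepsilon,(j+\tfrac12)\varepsilon\bigr),\qquad j=|w|,$$
are pairwise disjoint. Over $T_{i,w}$ define
$$\theta=\theta_{ij}+w_1+\dots+w_j.$$

Let $\mathcal G\subset\mathbb B$ consist of the following points and their conjugates:

* all points over the rectangles $T_{i,w}$;
* the points over the open lower edge of $T_{i,wn}$ at which $n_{ij}=n$, where $j=|wn|$;
* the points over the common open edge of $T_{i-1,\emptyset}$ and $T_{i,\emptyset}$ at which $\theta_{i-1,0}=\theta_{i0}$.

Over each of these edges we have kept exactly the points where the two definitions of $\theta$ agree. Thus $\mathcal G$ is open in $\mathbb B$, and $\theta$ extends to an angle on $\mathcal G$ with $\theta\circ\sigma=\bar\theta$. The set $\mathcal G$ misses $K$. It contains $L$, because the $\theta_{i0}$ are normalized. Put $\mathcal T=\mathbb B\setminus\mathcal G$.

**Step 4: $\widehat{\mathcal T}$ misses $L$.** We first prove:

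$(*)$ *Let $S\subset\mathbb C$ be open and connected, and let $E\subset\mathcal G$ be open and closed in $\mathbb B_S$. If $E$ misses $\widehat{\mathcal T}$ over one point of $S$, then $E$ misses $\widehat{\mathcal T}$.*

The set $Z=P(E\cap\widehat{\mathcal T})$ is closed in $S$ and is not all of $S$. If it is nonempty, there is a closed disk $D\subset S$ whose centre $\zeta_0$ is not in $Z$ and whose interior meets $Z$. The compact set $E\cap\widehat{\mathcal T}\cap P^{-1}(D)$ misses $\mathcal T$. Since $\widehat{\mathcal T}\subset\mathbb B$, its relative boundary in $\widehat{\mathcal T}$ lies over $\partial D$. The function $1/(P-\zeta_0)$ then contradicts Rossi's principle. This proves $(*)$.

We now show, by downward induction on $|w|$, that $\widehat{\mathcal T}$ has no point over $T_{i,w}$. For long words there is no point of $\mathbb B$ there. Suppose the claim holds for all $wn$, $n\in\Lambda$. Apply $(*)$ with $S$ the union of $T_{i,w}$, $T_{i,wn}$ and their common open edge, and with $E=\mathbb B_S\cap\{n_{i,|w|+1}=n\}$. As $n$ varies, these sets $E$ cover the part of $\mathbb B$ over $T_{i,w}$. This proves the claim.

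Finally apply $(*)$ with $S$ the union of $T_{i-1,\emptyset}$, $T_{i,\emptyset}$ and their common open edge, and with $E=\mathbb B_S\cap\{\theta_{i-1,0}=\theta_{i0}\}$. This shows that $L\cap\widehat{\mathcal T}=\emptyset$.

**Step 5: the polynomial.** For $p\in L$, choose a polynomial $g$ with $|g(p)|>1>\max_{\mathcal T}|g|$. The real polynomial $g\cdot\overline{g\circ\sigma}$ is nonnegative on $\mathbb R^2$, exceeds $1$ at real points near $p$, and has modulus less than $1$ on $\mathcal T$. Let $Q$ be a sum of high powers of finitely many such polynomials, minus $1$. Then $Q>6$ on $L$ and $\operatorname{Re}Q<0$ on $\mathcal T$. ∎

## 4. Removing small deformations

Let $Y$ be a Stein manifold with an antiholomorphic involution $\sigma$ and a real holomorphic volume or symplectic form $\omega$. Let $Y_c$ denote the open sublevel sets of a smooth $\sigma$-invariant strictly plurisubharmonic exhaustion.

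A *deformation* of $\omega$ on $Y_{c'}$ is a smooth complex-valued form $\omega'$ with three properties: $\sigma^*\omega'=\overline{\omega'}$; locally $\omega'$ is the pull-back of $\omega$ by a diffeomorphism; and $\omega'-\omega$ is exact.

The next lemma combines Hamilton's stability theorem [Ha] with Moser's argument. We include a proof because we need continuous dependence.

**Lemma 3.** *Let $c<c'$. To each deformation $\omega'$ on $Y_{c'}$ close enough to $\omega$ one can assign continuously a real smooth embedding $\Phi:Y_c\to Y$ with $\Phi^*\omega=\omega'$, in such a way that $\Phi=\mathrm{id}$ when $\omega'=\omega$.*

*Proof.* Fix $c<c_1<c_2<c_3<c'$. The kernel of $\omega'$ defines an integrable complex structure $J$, depending continuously on $\omega'$, for which $\sigma$ is antiholomorphic. For $\omega'$ near $\omega$, the exhaustion is strictly $J$-plurisubharmonic on $\overline{Y_{c_3}}$. Hence $(Y_{c_3},J)$ is Stein and its sublevel sets are Runge.

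The closed subspaces $\mathcal O(Y_{c_3},J)\subset C^\infty(Y_{c_3},\mathbb C)$ depend lower semicontinuously on $\omega'$. To see this, let $J_n\to J$, let $F$ be $J$-holomorphic, and let $e<c_3$. Then $\bar\partial_{J_n}F\to0$ smoothly on $\overline{Y_e}$.

Hörmander's estimate gives solutions of $\bar\partial_{J_n}F_n=\bar\partial_{J_n}F$ on $Y_e$ with $F_n\to0$ in $L^2$. Its constant is uniform in $n$: use the $J_n$-Levi form of the exhaustion as Kähler metric, and a fixed large multiple of the exhaustion as weight. By interior elliptic estimates, $F_n\to0$ smoothly on compact sets. By the Runge property, $F-F_n$ can be approximated on compact subsets of $Y_e$ by elements of $\mathcal O(Y_{c_3},J_n)$. This proves lower semicontinuity.

Choose a real proper holomorphic embedding $Y\subset\mathbb C^n$ and a real holomorphic retraction of a neighbourhood onto $Y$. (In the usual construction of the retraction, average the splitting of the normal bundle under $\sigma$.) Michael's theorem gives $J$-holomorphic maps $Y_{c_3}\to\mathbb C^n$, continuous in $\omega'$ and equal to the inclusion at $\omega$. Average them under $\sigma$ and compose with the retraction. This gives real $J$-holomorphic embeddings $\Phi_1:Y_{c_2}\to Y$ close to the identity.

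On $Y_{c_1}$ the form $\omega''=(\Phi_1)_*\omega'$ is holomorphic and close to $\omega$, and $\omega''-\omega$ is exact. On a Stein manifold, the image of $d$ on holomorphic $(k-1)$-forms is the space of closed holomorphic $k$-forms with zero periods, which is a closed subspace. By Michael's theorem and averaging, $\omega''-\omega=d\xi$ with $\xi$ real, holomorphic, continuous in $\omega'$, and zero when $\omega'=\omega$.

Define holomorphic fields $Z_s$ by $i_{Z_s}(\omega+s\,d\xi)=-\xi$. Their time-one map $\Phi_2$ is defined near $\overline{Y_c}$, is close to the identity, and satisfies $\Phi_2^*\omega''=\omega$. Take $\Phi=\Phi_2^{-1}\Phi_1$. ∎

## 5. Straightening a map close to a rotation

Let $\phi$ be a smooth map close to the identity and $b$ a $(k-1)$-cycle. Write $\mathrm{fl}(\phi,b)$ for the integral of $\omega$ over the prism of short geodesics from $b$ to $\phi b$. By Stokes' theorem, for every $k$-chain $C$,
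$$\int_C(\phi^*\omega-\omega)=\mathrm{fl}(\phi,\partial C),\qquad \mathrm{fl}(\phi\phi',b)=\mathrm{fl}(\phi,\phi'b)+\mathrm{fl}(\phi',b).\tag{1}$$
If $\phi$ preserves $\omega$, then $\mathrm{fl}(\phi,b)$ depends only on the homology class of $b$ in the region where $\phi$ is close to the identity.

Let $\mathcal D_r$ be the space of real holomorphic maps $W_r\to M^c$ that preserve $\omega$ and restrict to diffeomorphisms of $M$. Let $\mathcal D_r(\beta)$ be the subspace of those $g$ for which $R_{-\beta}g$ is within a fixed small distance of the identity on $M$ and
$$\mathrm{fl}(R_{-\beta}g,b)=0\quad\text{for every $(k-1)$-cycle $b$ contained in an orbit in $M$.}\tag{2}$$
Condition (2) is automatic if $k>2$. If $k=2$, it suffices to check it on one orbit, since all the loops $t\mapsto R_tx$ are homotopic.

Fix a chart, $r<r_0$, $\alpha\in\frac1q\mathbb Z$, and $\beta=\alpha+\delta$ with $\delta\ne0$ real. Put $N^\circ=N\cap W_r\cap\{uv\ne0\}$ and
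$$\widetilde N=\{(x,\tau)\in N^\circ\times\mathbb C:\ (u/v)^q(x)=e^{4\pi imq\tau}\},\qquad \widetilde R(x,\tau)=(R_\beta x,\tau+\delta).$$
The projection $\mathrm{pr}:\widetilde N\to N^\circ$ is a covering. We give $\widetilde N$ the lifted form and metric, and the conjugation $(x,\tau)\mapsto(\sigma x,\bar\tau)$.

**Lemma 4.** *Let $Z\Subset\widetilde N$ be open and invariant under conjugation. To each $g\in\mathcal D_r(\beta)$ close enough to $R_\beta$ one can assign continuously a real $\omega$-preserving map $\Psi_g:Z\to M^c$ such that $\Psi_{R_\beta}=\mathrm{pr}$ and $g\Psi_g=\Psi_g\widetilde R$ on $Z\cap\widetilde R^{-1}Z$.*

*Proof.* The map $\widetilde R$ generates a free and proper action of $\mathbb Z$. Let $Y$ be the quotient. The function
$$\frac1{r-\rho}+\frac1{4a^2-\operatorname{Re}(z\cdot z)}+\frac1{|uv|^2}$$
is an invariant strictly plurisubharmonic exhaustion of $N^\circ$. Since $\operatorname{Im}\tau$ is a function of $x$ and $\widetilde R$ translates $\operatorname{Re}\tau$, it induces an exhaustion of $Y$. So $Y$ is Stein. Choose $c<c'$, with $c'$ a regular value, such that $Y_c$ contains the image of $\overline Z$. Let $\widetilde N'$ be the preimage of $Y_{c'}$.

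On any given compact subset of $\widetilde N$, a map $g$ close to $R_\beta$ lifts to a map $\tilde g$ close to $\widetilde R$. Put $\xi=\operatorname{Re}\tau/\delta$. On $\widetilde N'\cap\{0\le\xi\le1\}$, let $\Psi_0$ interpolate between the identity near $\xi=0$ and $\tilde g\widetilde R^{-1}$ near $\xi=1$. Extend it by the rule
$$\Psi_0\widetilde R=\tilde g\Psi_0$$
to $\widetilde N'\cap\{|\xi|\le n\}$, for a large fixed $n$. Then $\Psi_0$ is real, close to the identity and continuous in $g$. Since $\tilde g$ preserves $\omega$, the form $\Psi_0^*\omega$ is $\widetilde R$-invariant. It descends to a form $\omega'$ on $Y_{c'}$.

We check that $\omega'-\omega$ is exact. It suffices to test finitely many $k$-cycles, so we may assume that the chains below lie in the domain of $\Psi_0$. Each cycle lifts to a finite chain $C$ with $\partial C=\widetilde Rb-b$ for some finite chain $b$. The finite chain $\partial b$ is $\widetilde R$-invariant, hence zero. By (1),
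$$\begin{aligned}\int_C(\Psi_0^*\omega-\omega)&=\mathrm{fl}(\widetilde R^{-1}\Psi_0\widetilde R,b)-\mathrm{fl}(\Psi_0,b)\\&=\mathrm{fl}(\widetilde R^{-1}\tilde g,\Psi_0b)=\mathrm{fl}(R_{-\beta}g,\mathrm{pr}\,b).\end{aligned}$$
The cycle $\mathrm{pr}\,b$ lies in the complexified chart. It is therefore homologous in $M^c$, and hence in $W_r$, to a cycle in an orbit. So the last term vanishes by (2).

Lemma 3 now gives $\Phi$. Its lift $\widetilde\Phi$ close to the identity commutes with $\widetilde R$. Take $\Psi_g=\mathrm{pr}\circ\Psi_0\circ\widetilde\Phi^{-1}$. ∎

## 6. The conjugation operator

Write $\mathrm{Diff}(M,\omega)$ for the group of smooth diffeomorphisms preserving $\omega$.

**Proposition 5.** *Let $0<r<r'<r_0$, let $q$ be admissible, let $\alpha\in\frac1q\mathbb Z$, and let $h$ be $q$-elementary. Let $\mathcal U$ be a neighbourhood of $R_\alpha$ in $\mathcal D_r(\alpha)$, and $\mathcal V$ a neighbourhood of $h$ in $\mathrm{Diff}(M,\omega)$. For every $\beta\ne\alpha$ close enough to $\alpha$, there are a neighbourhood $\mathcal U'$ of $R_\beta$ in $\mathcal D_{r'}(\beta)$ and continuous maps*
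$$\mathcal P:\mathcal U'\to\mathcal U,\qquad K:\mathcal U'\to\mathcal V$$
*such that $\mathcal P(g)=K(g)^{-1}\,g\,K(g)$ on $M$.*

*Proof.* **Step 1: a region with a time function.** Let $L_0\subset O_q$ be a compact set supporting the invariant forms that generate $h$. In the corresponding chart put
$$U=u^qe^{n(a^2-z\cdot z)},\qquad V=v^qe^{n(a^2-z\cdot z)}.$$
Fix $n$ so large that $|U|>1$ on $L_0$ and $|UV|<1$ on the boundary of $N$ in $W$. With $U,V$ viewed as the coordinates of §3, this defines a bounded, real, $R_{1/q}$-invariant map $N\to\mathbb C^2$. Apply Lemma 2 to the image of $L_0$ and to a ball containing the image of $N$. Write $Q$ also for the entire function $Q(U,V)$ on the chart's $\mathbb C^d$.

Define $\eta=\max(\operatorname{Re}Q,0)$ on $N$ and $\eta=0$ on $W\setminus N$, and put $\mathcal C=\{\eta>0\}$. Since $\operatorname{Re}UV>1$ on $\mathcal C$, the function $\eta$ is continuous on $W$. It is smooth on $\mathcal C$, invariant under $\sigma$ and $R_{1/q}$, and greater than $6$ on $L_0$.

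On $\mathcal C$, the function $\tau=\theta(U,V)/(mq)$ is real and holomorphic, and
$$(u/v)^q=e^{4\pi imq\tau},\qquad X\tau=1,\qquad\tau\circ R_{1/q}=\tau.\tag{3}$$

**Step 2: a holomorphic model of $h$.** The function $(u/v)e^{-4\pi im\tau}$ on $\mathcal C$ takes values in the $q$-th roots of unity. The map $R_{1/q}$ multiplies it by the primitive root $e^{4\pi im/q}$. Hence $\mathcal C$ is the disjoint union of the $q$ translates of the open $\sigma$-invariant set $\mathcal C_0$ where this function equals $1$.

Over $\mathcal C_0$, the map $\kappa$ has a real holomorphic section $s$. In type II take $s=\kappa^{-1}$. In type I take the lift with $t-\tau\in\{0,\frac1{2m}\}$. The section transports $h|_{\mathcal C_0\cap M}$ to an element of $\mathcal H(\mathbb R^d\cap\{Q>6\})$. Apply Lemma 1 with $Q-6$ to obtain automorphisms $A_j$. On $\mathcal C_0$ put
$$X_j=s^*A_j^*X,\qquad h_j=\kappa A_js,$$
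and extend both to $\mathcal C$ by $R_{1/q}$-equivariance.

The field $X_j$ is real, holomorphic and $\omega$-preserving on **all** of $\mathcal C$. The map $h_j$ need not be defined on all of $\mathcal C$. However, for large $j$:

* it is defined on any given compact subset of $\{0<\eta<6\}$, and $h_j\to\mathrm{id}$ there;
* it is defined on any given compact subset of $\mathcal C\cap M$, and $h_j\to h$ there.

Where it is defined, $h_j$ is real, preserves $\omega$, commutes with $R_\alpha$, and maps $X_j$ to $X$.

**Step 3: gluing.** Fix $r<r_1<r_2<r'$. We make three choices in this order: $j$ large, then $\delta=\beta-\alpha$ small and nonzero, then $g$ close to $R_\beta$. Each map below is defined on a neighbourhood of the indicated subset of $\overline{W_{r_2}}$.

By (3), the map $x\mapsto(x,\tau(x))$ lifts $\mathcal C\cap W_{r'}$ to the covering of §5, taken with radius $r'$. For small $\delta$ we have $\tau(R_\beta x)=\tau(x)+\delta$ on any given compact subset of $\mathcal C$. So Lemma 4 gives a real $\omega$-preserving map $\Psi(x)=\Psi_g(x,\tau(x))$ on $\{\eta\ge\frac14\}$. It is close to the identity and satisfies $g\Psi=\Psi R_\beta$.

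Put $\gamma=\Psi h_j$. On $\{\frac12\le\eta\le5\}$, and also on $M\cap\{\eta\ge\frac12\}$, we have
$$\gamma\circ R_\alpha\circ\exp(\delta X_j)=g\circ\gamma.\tag{4}$$
On the first of these sets $\gamma$ is close to the identity. On $\{\eta\le5\}$, let $\Gamma$ interpolate between the identity on $\{\eta\le\frac23\}$ and $\gamma$ on $\{\eta\ge1\}$. It is a real embedding close to the identity. On $W_{r_2}$ define
$$\omega'=\begin{cases}\Gamma^*\omega&\text{on }\{\eta<5\},\\ \omega&\text{on }\{\eta>1\},\end{cases}\qquad F=\begin{cases}\Gamma^{-1}g\Gamma&\text{on }\{\eta<4\},\\ R_\alpha\exp(\delta X_j)&\text{on }\{\eta>2\}.\end{cases}$$
The definitions agree on the overlaps, because $\gamma$ preserves $\omega$ and satisfies (4). Both objects are real, and $F$ preserves $\omega'$. By the order of our choices, $\omega'$ is arbitrarily close to $\omega$, and $F$ is arbitrarily close to $R_\alpha$.

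On $M$, define $H=\Gamma$ on $\{\eta<5\}$ and $H=\gamma$ on $\{\eta>1\}$. Then $H$ is arbitrarily close to $h$, so it is a diffeomorphism homotopic to the identity. Moreover, on $M$,
$$HF=gH,\qquad H^*\omega=\omega'.$$
Since $W_{r_2}$ deformation retracts onto $M$, the second identity shows that $\omega'-\omega$ is exact.

Lemma 3 gives a real embedding $\Phi$ of $W_{r_1}$, close to the identity, with $\Phi^*\omega=\omega'$. Set
$$\mathcal P(g)=\Phi F\Phi^{-1}|_{W_r},\qquad K(g)=H\Phi^{-1}|_M.$$
The map $\mathcal P(g)$ preserves $\omega$, so it is holomorphic. It is real and close to $R_\alpha$. The map $K(g)$ preserves $\omega$, lies in $\mathcal V$, and gives the required conjugacy. Every construction above is continuous in $g$.

It remains to check (2) for $\mathcal P(g)$. Take a cycle $b$ in an orbit in $\kappa\{a<|z|<3a\}$. Near this orbit, $K=K(g)$ is close to the identity. Write
$$R_{-\alpha}\mathcal P(g)=R_\delta\circ(R_{-\beta}K^{-1}R_\beta)\circ(R_{-\beta}g)\circ K.$$
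The fluxes of the four factors through $b$ are $0$, $-\mathrm{fl}(K,b)$, $0$ and $\mathrm{fl}(K,b)$. Their sum is zero, so $\mathcal P(g)\in\mathcal U$. ∎

### Iteration

Fix $r_*\in(0,r_0)$. Call a pair $(\alpha,H)\in\mathbb R\times\mathrm{Diff}(M,\omega)$ *flexible* if there are $r<r_0$, a neighbourhood $\mathcal U$ of $R_\alpha$ in $\mathcal D_r(\alpha)$, and a continuous map $K:\mathcal U\to\mathrm{Diff}(M,\omega)$ such that:

* $K(R_\alpha)=H$;
* $K(g)^{-1}gK(g)$ extends to an element of $\mathcal D_{r_*}$ that depends continuously on $g$.

In particular, $f_{\alpha,H}=H^{-1}R_\alpha H$ then belongs to $\mathcal D_{r_*}$. Every pair $(\alpha,\mathrm{id})$ is flexible.

**Theorem C (local approximation-by-conjugacy principle).** *Let $(\alpha,H)$ be flexible, with $\alpha\in\frac1q\mathbb Z$ and $q$ admissible, and let $h$ be $q$-elementary. Let $\mathcal V$ be a neighbourhood of $hH$ in $\mathrm{Diff}(M,\omega)$, and $\mathcal N$ a neighbourhood of $f_{\alpha,H}$ in $\mathcal D_{r_*}$. For every $\beta\ne\alpha$ close enough to $\alpha$ there is $H'\in\mathcal V$ such that $(\beta,H')$ is flexible and $f_{\beta,H'}\in\mathcal N$.*

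*Proof.* Let $r,\mathcal U,K_1$ witness flexibility. Shrink $\mathcal U$ so that $K_1(g)$ is close to $H$ and $K_1(g)^{-1}gK_1(g)\in\mathcal N$ for all $g\in\mathcal U$. Proposition 5, with any $r'\in(r,r_0)$, gives maps $\mathcal P$ and $K_2$, with $K_2$ close to $h$. Put $K(g)=K_2(g)\,K_1(\mathcal P(g))$. Then
$$K(g)^{-1}gK(g)=K_1(\mathcal Pg)^{-1}\,(\mathcal Pg)\,K_1(\mathcal Pg).$$
So $H'=K(R_\beta)$ has the required properties. ∎

## 7. Elementary conjugacies suffice

The rest of the proof takes place in the smooth category. Write $\mathrm{Av}\,\psi=\int_{\mathbb T}\psi\circ R_t\,dt$. For a continuous invariant function $\lambda:M\to[0,\frac12]$, not identically zero, put
$$\langle\psi\rangle_\lambda=\frac{\int\lambda\psi\,d\mu}{\int\lambda\,d\mu},\qquad T_\lambda\psi=(1-\lambda)\psi+\lambda\langle\psi\rangle_\lambda.$$
Call $\lambda$ *attainable* if, for every real $\psi\in C(M)$, every $\varepsilon>0$ and all large admissible $q$, there is a $q$-elementary $h$ with
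$$\|\mathrm{Av}(\psi\circ h)-T_\lambda\mathrm{Av}\,\psi\|_\infty<\varepsilon.$$

**Lemma 6.** *For every $x\notin\mathrm{Fix}$ there is an attainable $\lambda$ with $\lambda(x)>0$.*

*Proof.* Choose a core containing $x$, and move $x$ along its orbit so that $u(x)>0$. Near $x$ there are coordinates in which $\omega$ is standard and $X$ is constant. After a linear change preserving $\omega$, all coordinates of $X$ are nonzero.

Let $\Sigma$ be a small disk around $x$ in the hypersurface $\{\arg u=0\}$. Let $b:\Sigma\to[0,\frac1{2m})$ be continuous and compactly supported, with $\{b>0\}$ a disk containing $x$. Put
$$\Sigma_q=\{R_ty:\ y\in\Sigma,\ 0<t<b(y)/q\},\qquad\lambda=q\,\mathrm{Av}\,1_{\Sigma_q}.$$
The set $\Sigma_q$ is open, connected and contained in the sector. For large $q$ it lies in our coordinate neighbourhood. The value $\lambda(p)$ is the sum of $b(R_tp)$ over the at most $m$ times $t\in\mathbb T$ with $R_tp\in\Sigma$. So $\lambda$ is continuous, independent of $q$, at most $\frac12$, and positive at $x$.

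If $h$ commutes with $R_{1/q}$, then $\mathrm{Av}(\psi\circ h)$ does not change when $\psi$ is replaced by its average over the powers of $R_{1/q}$. That average tends uniformly to $\mathrm{Av}\,\psi$. So we may assume that $\psi$ is invariant, and we now fix a large $q$.

By exhausting $\Sigma_q$, choose a finite union $\Omega\subset\Sigma_q$ of closed cubes of a grid, with connected interior, such that $q\,\mathrm{Av}\,1_\Omega$ is uniformly close to $\lambda$. The mean $\psi_\Omega$ of $\psi$ over $\Omega$ is then close to $\langle\psi\rangle_\lambda$.

Fix a large integer $\ell$ and a small $\varepsilon'>0$. Divide every cube into $(\ell n)^d$ equal cells. In each cell take the concentric *inner cube* of ratio $1-\varepsilon'$.

Every permutation of the inner cubes is realized by an element of $\mathcal H(\operatorname{int}\Omega)$, as in [AK, Ka]. It suffices to exchange two adjacent ones within the union of their cells. Take a coordinate plane containing the direction of adjacency, chosen symplectic in the symplectic case. In this plane, exchange the two inner squares by a compactly supported Hamiltonian isotopy of the $2\times1$ rectangle. Multiply its Hamiltonian by a cutoff in the remaining variables, and in the volume case also by the wedge product of their differentials.

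Colour the cells by their first grid index modulo $\ell$. Separately, order the cells by the value of $\psi$ at their centres, and split them into $\ell$ consecutive groups of equal size. Let $h$ send the inner cubes of colour $i$ onto those of group $i$, and extend it to a $q$-elementary map.

Each orbit meets $\Omega$ in a number of segments parallel to $X$ that is bounded independently of $n$. Since no coordinate of $X$ vanishes, each segment spends equal times in the $\ell$ colours up to $O(1/n)$. It spends time $O(\varepsilon')+O(1/n)$ outside the inner cubes. Also, any average of $\psi$ giving equal weight to the $\ell$ groups differs from $\psi_\Omega$ by at most $\operatorname{osc}(\psi)/\ell+o(1)$ as $n\to\infty$.

Thus, for suitable $\ell$, $\varepsilon'$ and $n$, the function
$$\mathrm{Av}(\psi\circ h)-\psi=q\,\mathrm{Av}\bigl(1_\Omega\cdot(\psi\circ h-\psi)\bigr)$$
is uniformly close to $(q\,\mathrm{Av}\,1_\Omega)(\psi_\Omega-\psi)$, and hence to $\lambda(\langle\psi\rangle_\lambda-\psi)$. ∎

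**Lemma 7.** *Let $\psi$ be real, continuous and invariant, with $\int\psi\,d\mu<c$ and $\psi<c$ on $\mathrm{Fix}$. Some finite product of operators $T_\lambda$, with each $\lambda$ attainable, maps $\psi$ to a function that is everywhere less than $c$.*

*Proof.* The set $\mathrm{Fix}$ has codimension at least two. So $M\setminus\mathrm{Fix}$ contains a compact connected set of nearly full measure that contains $\{\psi\ge c\}$. Cover it by finitely many sets $Z_i=\{\lambda_i>0\}$ that meet it, with each $\lambda_i$ attainable. The intersection graph of the $Z_i$ is connected, and the mean $\psi_Z$ of $\psi$ over $Z=\bigcup Z_i$ is less than $c$.

Apply the $T_{\lambda_i}$ cyclically, obtaining a uniformly bounded sequence $\psi_n$. It equals $\psi$ outside $Z$ and has mean $\psi_Z$ on $Z$. For any $\varphi$, with $e=\varphi-\langle\varphi\rangle_\lambda$, we have
$$\|\varphi\|_2^2-\|T_\lambda\varphi\|_2^2=\int(2\lambda-\lambda^2)e^2\,d\mu\ \ge\int\lambda e^2\,d\mu\ \ge\|T_\lambda\varphi-\varphi\|_2^2.$$
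Hence $\|\psi_{n+1}-\psi_n\|_2\to0$, and $\int\lambda_i(\psi_n-\langle\psi_n\rangle_{\lambda_i})^2d\mu\to0$ for every $i$. By connectedness of the graph, the differences between the numbers $\langle\psi_n\rangle_{\lambda_i}$ tend to zero. So $\psi_n-\langle\psi_n\rangle_{\lambda_i}\to0$ in measure on $Z$, and therefore $\langle\psi_n\rangle_{\lambda_i}\to\psi_Z$.

From some index $n_0$ on, all these numbers are less than some $c'<c$. Points where $\psi_{n_0}<c$ then keep this property. The remaining points form a compact subset of $Z$. There, each cycle multiplies $(\psi_n-c')_+$ by at most $\prod_i(1-\lambda_i)$, which is bounded away from $1$. ∎

For $\psi\in L^2(\mu)$ put
$$\Delta(\psi)=\sup_s\ \inf_{|\zeta|=1}\|\psi\circ R_s-\zeta\psi\|_2 .$$

**Lemma 8.** *There is $c_0>0$ with the following property. If $|\psi|=1$ almost everywhere and $\|\mathrm{Av}\,\psi\|_2<\frac12$, then for all large admissible $q$ there is a $q$-elementary $h$ with $\Delta(\psi\circ h)>c_0$.*

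*Proof.* In the first special chart let $Z=\{|z|\le a/2\}$ and $Z'=\{a<|z|<3a\}$. Put $\nu=\mu(Z)\le\mu(Z')$ and $c_0=\nu/20$. Write $\|\cdot\|_E$ for the norm of $L^2(E)$.

If $|\varphi|=1$, $\Delta(\varphi)\le c_0$ and $\mu(E)\ge\nu$, then for every $s$,
$$\|\varphi\circ R_s-\varphi\|_2\le\bigl(2c_0+\|\varphi\circ R_s-\varphi\|_E\bigr)/\sqrt\nu.\tag{5}$$
Indeed, the minimizing $\zeta$ satisfies $|\zeta-1|\sqrt\nu\le c_0+\|\varphi\circ R_s-\varphi\|_E$.

If $\Delta(\psi)>c_0$, take $h=\mathrm{id}$. Otherwise, note that the mean over $s$ of $\|\psi\circ R_s-\psi\|_2^2$ is $2-2\|\mathrm{Av}\,\psi\|_2^2>1$. So (5) gives $s\in[0,1)$ with $\|\psi\circ R_s-\psi\|_Z\ge\sqrt\nu/2$.

Let $S_0$ be the translation of $z_1$ by $sa/4$, and let $S_1=S_0R_s$. Since
$$\psi\circ R_s-\psi=(\psi-\psi\circ S_0)\circ R_s+(\psi\circ S_1-\psi),$$
one of these two maps, say $S$, satisfies $\|\psi\circ S-\psi\|_Z\ge\sqrt\nu/4$. The map $S_0$ preserves $t$, and $S_1$ preserves $t-4z_1/a$. So in one of the special charts, $S$ is a translation preserving $u$.

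In that chart let $Z_q=Z\cap\{|\arg u^q|\le\pi/4\}$. Cutting off a potential of the translation in the sector gives a $q$-elementary $h$ that equals $S$ on $Z_q$ and is supported in $O\cap\{|\arg u^q|<\pi/2\}$.

Put $\varphi=\psi\circ h$ and $R'=R_{1/(2q)}$. On $R'^{-1}Z_q$ we have $\varphi\circ R'-\varphi=\psi\circ S\circ R'-\psi$. As $q\to\infty$, the functions $1_{Z_q}$ tend weak-$*$ to $\frac14 1_Z$, and $\psi\circ R'\to\psi$ in $L^2$. Therefore
$$\|\varphi\circ R'-\varphi\|_2\ge\sqrt\nu/8-o(1),\qquad\|\varphi\circ R'-\varphi\|_{Z'}=o(1).$$
If $\Delta(\varphi)\le c_0$, then (5) bounds the first norm by $\sqrt\nu/10+o(1)$. For large $q$ this is a contradiction. ∎

## 8. Proof of Theorem A

### Moves

We use flexible pairs $(\alpha,H)$ with $\alpha$ rational of admissible denominator. Such rationals are dense. Suppose a $q$-elementary map $h_q$ is given for every large admissible $q$. A *move* consists of two applications of Theorem C.

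1. With $h=\mathrm{id}$, pass to $(\alpha',H')$, where $H'$ is close to $H$ and the denominator $q$ of $\alpha'$ is large.
2. With $h=h_q^{-1}$, pass to $(\alpha'',H'')$, where $H''$ is close to $h_q^{-1}H'$ and the denominator of $\alpha''$ is large.

Let $\varphi$ be a given function in $C(M)$ or in $L^2(\mu)$. A move replaces $\psi=\varphi\circ H^{-1}$ by a function arbitrarily close to $\psi\circ h_q$ in the corresponding norm. It changes $\alpha$, and the map $f_{\alpha,H}\in\mathcal D_{r_*}$, arbitrarily little. It also changes the 1-jet of $H^{-1}$ along $\mathrm{Fix}$ arbitrarily little, because $h_q$ is the identity near $\mathrm{Fix}$.

Starting from any such pair, finitely many moves accomplish either of the following tasks.

**(a)** Let $\varphi\in C(M)$ be real, and let $c$ exceed both $\int\varphi\,d\mu$ and the values of $\varphi\circ H^{-1}$ on $\mathrm{Fix}$. By Lemma 7, and since the $T_\lambda$ do not increase uniform distances, we reach a pair with $\mathrm{Av}(\varphi\circ H^{-1})<c$ everywhere. One more move, with $h_q=\mathrm{id}$, makes the denominator so large that $f=f_{\alpha,H}$ satisfies
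$$\frac1p\sum_{i=0}^{p-1}\varphi\circ f^i<c\ \text{ on }M,\quad\text{for some }p\ge1.\tag{6}$$

**(b)** Let $|\varphi|=1$, and suppose that $\|\mathrm{Av}(\varphi\circ H^{-1})\|_2<\frac12$. By Lemma 8 we reach a pair with $\Delta(\varphi\circ H^{-1})>c_0/2$. One more move, with $h_q=\mathrm{id}$, makes the multiples of $\alpha$ so dense that $f=f_{\alpha,H}$ satisfies
$$\inf_{|\zeta|=1}\|\varphi\circ f^p-\zeta\varphi\|_2>c_0/2\quad\text{for some }p\ge1.\tag{7}$$

Conditions (6) and (7) are $C^0$-open among $\mu$-preserving diffeomorphisms.

### The construction

Take a countable dense subset of $C(M,\mathbb R)$, and a countable dense subset of $\{\varphi\in L^2:|\varphi|=1,\ \int\varphi\,d\mu=0\}$. List their elements in one sequence, each infinitely often. Start from $(\alpha_1,\mathrm{id})$, with $\alpha_1$ close to the prescribed $t$.

At stage $n$ we have a pair $(\alpha_n,H_n)$ and the map $f_n=f_{\alpha_n,H_n}$. Let $\varphi$ be the $n$-th function in the list.

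* If $\varphi$ comes from the first set, perform (a) with
$$c=\max\Bigl(\int\varphi\,d\mu,\ \max_{\mathrm{Fix}}\varphi\circ H_n^{-1}\Bigr)+\frac1n,\qquad\text{where }\max\emptyset=-\infty.$$
* If $\varphi$ comes from the second set, perform (b) if its hypothesis holds.

End the stage with a move with $h_q=\mathrm{id}$, so that $\alpha_{n+1}$ has denominator $q_{n+1}>n$ and differs from the $n$-th element of a fixed enumeration of $\mathbb Q$.

Make the successive changes so small that the following hold.

* The $f_n$ converge uniformly on $\overline{W_{r_*/2}}$ to a map $f$ close to $R_t$.
* Every instance of (6) or (7) that has been achieved holds for $f$.
* The iterates $f^{q_n}$ tend uniformly to the identity on $M$. This can be arranged because $f_n^{q_n}=\mathrm{id}$.
* The $\alpha_n$ converge to an irrational number $\alpha$.
* The 1-jets of $H_n^{-1}$ along $\mathrm{Fix}$ converge, with invertible limiting derivatives, and $\iota=\lim H_n^{-1}|_{\mathrm{Fix}}$ is a $C^1$ embedding.

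The limit $f$ is real, holomorphic and preserves $\omega$. Its restriction to $M$ is a local diffeomorphism of degree one, hence an analytic diffeomorphism.

Passing to the limit in $f_nH_n^{-1}=H_n^{-1}R_{\alpha_n}$ along $\mathrm{Fix}$ shows that $f$ fixes $\iota(\mathrm{Fix})$ pointwise, and gives assertion 3. If the action is Hamiltonian, then so is each $f_n$. So is $f$, because the Hamiltonian group is $C^1$-closed in the symplectomorphism group [On].

### Invariant measures

Let $\nu$ be an $f$-invariant probability measure. By (6) and density,
$$\int\varphi\,d\nu\le\max\Bigl(\int\varphi\,d\mu,\ \max_{\iota(\mathrm{Fix})}\varphi\Bigr)\qquad\text{for all }\varphi\in C(M,\mathbb R).$$
By the Hahn–Banach theorem, $\nu$ is a convex combination of $\mu$ and a probability measure on $\iota(\mathrm{Fix})$. This set is $\mu$-null and consists of fixed points. Assertion 2 follows; in particular, $\mu$ is ergodic.

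Since $f^{q_n}\to\mathrm{id}$, every invariant measure has zero entropy. By the variational principle, so does $f$.

### Weak mixing

Suppose $f$ has a nonconstant eigenfunction in $L^2(\mu)$. By ergodicity, it has mean zero and may be taken of modulus one. Choose $\varphi$ in the second dense set within distance $c_0/8$ of it. Then (7) fails for $\varphi$ and $f$.

By the mean ergodic theorem, some Birkhoff average of $\varphi$ under $f$ has $L^2$ norm less than $\frac12$. The same holds under $f_n$ for all large $n$. The operator $\mathrm{Av}$ does not increase norms and is unchanged by composition with $R_{\alpha_n}$. Hence $\|\mathrm{Av}(\varphi\circ H_n^{-1})\|_2<\frac12$ for all large $n$. So task (b) was performed for $\varphi$ at some stage, and (7) holds for $f$. This contradiction shows that $f$ is weakly mixing, and completes the proof of Theorem A. ∎
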